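\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\hc}{\operatorname{hc}}
\newcommand{\av}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title[Smooth periodic solutions of wave equations]{Smooth periodic solutions of wave equations\\ with local nonlinearities\\ and forcing of arbitrary size}
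\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study wave equations on the torus $\T^d$ whose nonlinearity is a monic polynomial of odd degree $p\geq 3$ in the field, with smooth coefficients that depend on space and periodically on time. The nonlinearity is local, the coefficients and the external force may be arbitrarily large, and there is no upper bound on $d$ or $p$. If the equation is time-reversible, we show that for all periods $T$ outside a set of Hausdorff dimension zero it has infinitely many smooth $T$-periodic solutions, among them two with exactly $2l$ zeros per period for each large $l$. Without reversibility, we obtain infinitely many smooth solutions when an autonomous equation of this class is driven by a Baire generic force. The small divisors are controlled by showing that, along a rapidly oscillating approximate solution, the small eigenvalues of the linearized operator increase with the period.
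\end{abstract}

\maketitle
\tableofcontents

\section{A forced cubic field}

Let us first look at the simplest member of the class of equations treated in this paper. Put $\T=\R/2\pi\Z$, and let $u(t,x)$, $x\in\T^d$, be a real scalar field which interacts with itself and is driven by a force of period $T=2\pi/\omega$,
\begin{equation}\label{cubic}
\del_t^2u-\Delta u+u+u^3=f(\omega t,x),\qquad f\in C^\infty(\T^{1+d},\R).
\end{equation}
For instance, $f(t,x)=-\rho(x-q(t))$ is the source created by a particle of shape $\rho$ that is moved along a loop $q$. Equation \eqref{cubic} is the Hamiltonian system of
$$\int_{\T^d}\Big(\frac{\pi^2}{2}+\frac{|\nabla u|^2}{2}+\frac{u^2}{2}+\frac{u^4}{4}-f(\omega t,x)\,u\Big)\,dx,\qquad \pi=\del_tu.$$
We ask whether the field can respond smoothly and with the period $T$, no matter how large $f$ is.

Suppose for a moment that the cubic term is absent, and set $\nu=\omega^{-2}=T^2/(2\pi)^2$. The Fourier coefficients of a $T$-periodic solution then satisfy
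$$\big(\nu(|n'|^2+1)-n_0^2\big)\,\hat u(n)=\nu\hat f(n),\qquad n=(n_0,n')\in\Z\times\Z^d.$$
For Diophantine $\nu$ this defines a smooth function, but in general derivatives are lost. Fabert and Lamoree showed that the loss is harmless if the nonlinearity sees the field only through a convolution with a sufficiently regular kernel. Using Floer theory, and without any smallness assumption, they found periodic solutions of wave equations with such regularizing nonlinearities \cite{FL1} and proved a cuplength estimate for particle-field systems \cite{FL2}. The local term $u^3$ gains no derivatives, and the compactness on which these results rest is not available for \eqref{cubic}.

On the other hand, the cubic term creates large oscillations. If $U$ is a solution of $U''+U^3=0$ of minimal period $2\pi$, then $l\omega\,U(l\omega t)$ is a $T$-periodic solution of $\del_t^2u-\Delta u+u^3=0$ for every integer $l$. As $l\to\infty$, the mass term and the force become small compared to $u^3$. This suggests searching for solutions near these oscillations. The price is that the linearized operator now contains a potential of size $l^2$ and frequency $l$, so it is far from the free wave operator, and it has small divisors of its own.

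\section{Wave equations with polynomial self-interaction}\label{results}

Let $d\geq1$, $D=1+d$, and let $p=2r+1\geq 3$ be an odd integer. We consider the problem
\begin{equation}\label{nlw}
\del_t^2u-\Delta u+g(\omega t,x,u)=0,\qquad u(t+T,x)=u(t,x),\qquad x\in\T^d,
\end{equation}
where $\omega=2\pi/T$ and
$$g(t,x,u)=u^p+\sum_{i=0}^{p-1}a_i(t,x)\,u^i,\qquad a_i\in C^\infty(\T^D,\R).$$
The external force is $-a_0$. We use one of the following two conditions.
\begin{itemize}
\item[(G1)] The equation is reversible: all $a_i$ are invariant under $\iota(t,x)=(-t,x)$, or all $a_i$ are invariant under $\iota(t,x)=(-t,-x)$.
\item[(G2)] Either $p=3$, or the coefficients $a_i$ with $i>r$ do not depend on $t$.
\end{itemize}
Every equation $\del_t^2u-\Delta u+g_0(x,u)=f(\omega t,x)$ in our class satisfies (G2), and it satisfies (G1) if $f$ is even in time.

The period of a solution of $U''+U^p=0$ is proportional to $(\max U)^{-r}$. Hence there are exactly two even solutions of minimal period $2\pi$, which differ by a sign. We denote either of them by $U$.

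For $s>0$ the Hausdorff content $\hc_s(\Sigma)$ of $\Sigma\subset\R$ is the infimum of $\sum_i|J_i|^s$ over all countable covers of $\Sigma$ by intervals $J_i$. It is countably subadditive, and $\Sigma$ has Hausdorff dimension zero if and only if $\hc_s(\Sigma)=0$ for all $s>0$. For integers $R\geq2$ let
$$\DD_R=\big\{\nu\in[1/R,R]:\ |\nu k_2-k_1|\geq R^{-1}k_2^{-R}\ \text{ for all integers } k_1 \text{ and } k_2\geq1\big\}.$$
These compact sets increase with $R$, and their union is the set of positive Diophantine numbers. Its complement in $(0,\infty)$ consists of rational and Liouville numbers and has Hausdorff dimension zero.

\begin{theorem}\label{reversible}
Assume \emph{(G1)}. Then for all $T>0$ outside a set of Hausdorff dimension zero, problem \eqref{nlw} has infinitely many $C^\infty$ solutions. More precisely, for each such $T$ and every sufficiently large integer $l$ there are two $C^\infty$ solutions $u_l^\pm$ with $\pm u_l^\pm(0,0)>0$ such that, for every $x\in\T^d$, the function $u_l^\pm(\cdot,x)$ has exactly $2l$ zeros in $[0,T)$, all of them simple. They satisfy
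$$\max|u_l^\pm|=(l\omega)^{1/r}\big(\max U+o(1)\big)\qquad\text{as } l\to\infty.$$
\end{theorem}

\begin{theorem}\label{generic}
Let $a_1,\dots,a_{p-1}$ satisfy \emph{(G2)}. Then there is a residual set of $a_0\in C^\infty(\T^D,\R)$ with the following property. For all $T>0$ outside a set of Hausdorff dimension zero, problem \eqref{nlw} has a sequence of $C^\infty$ solutions which is unbounded in $C^0$.
\end{theorem}

In both theorems the exceptional set of periods depends on $g$.

For ordinary differential equations, statements of this kind go back to Morris \cite{Mo} and Bahri and Berestycki \cite{BaBe}. For wave equations the earlier work falls into two groups. Variational methods need no smallness; see Rabinowitz \cite{Ra}, the survey \cite{Br}, and Tanaka \cite{Ta}, who found infinitely many forced vibrations of a superlinear string. But they require $T$ to be a rational multiple of the length of the string, so that no small divisors occur. Badly approximable periods, which again form a null set, were treated by McKenna \cite{McK} for nonlinearities with small Lipschitz constant. KAM and Nash--Moser methods reach sets of periods of positive measure \cite{Ku,Wa,CW}, also for $d\geq2$ \cite{Bo,BB2}, but they require small amplitudes or a small parameter in front of the nonlinearity. The closest result in this group is that of Berti and Bolle \cite{BB2} on forced equations on $\T^d$. Large solutions have been obtained with computer assistance for particular periods \cite{AK,FM}, and in a fluid model for forces of high frequency \cite{BFMT}. We know of no earlier result, even for \eqref{cubic} with $d=1$, which gives a periodic solution for a general large even force and almost every period.

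\begin{remark}\upshape We add two comments on the scope of the theorems.
\begin{enumerate}
\item We do not prove that \emph{every} non-reversible force admits smooth solutions. The phase of the fast oscillation is undetermined to all orders in $1/l$, and we fix it either by the symmetry or by the generic force. The difficulty of combining such a degeneracy with small divisors is discussed in \cite{BB1}. We also do not claim that the exceptional set avoids all periods with Diophantine $\nu$.
\item For $d=1$ both theorems have counterparts for $-g$ in place of $g$, with the roles of $t$ and $x$ exchanged. Indeed, this exchange leads to equation \eqref{scaled} below with $\nu=\omega^2$, $b_i=a_i$ and $\beta\in\{0,1\}$, and the proofs apply without change.
\end{enumerate}
\end{remark}

For the model of the first section we obtain in addition subharmonic solutions of all orders.

\begin{corollary}
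Let $f(-t,x)=f(t,x)$. For all $T$ outside a set of Hausdorff dimension zero and every integer $k\geq1$, equation \eqref{cubic} has infinitely many smooth solutions which have period $kT$, but not period $k'T$ for any integer $1\leq k'<k$.
\end{corollary}

To see this, apply Theorem \ref{reversible} to the force $f(kt,x)$ and the period $kT$, and take $l$ coprime to $k$. If $u_l^\pm$ had period $k'T$, where we may assume that $k'$ divides $k$, it would have an even number of zeros in $[0,k'T)$. Then $k/k'$ would divide $l$, so $k'=k$.

The proof of the theorems has two parts.
\begin{enumerate}
\item In Section \ref{fast} we construct approximate solutions whose error is an arbitrarily high power of $1/l$, using the modulation expansion of Whitham \cite{Wh} and Luke \cite{Lu}. The main step is Proposition \ref{monotone}, by which the small eigenvalues of the linearized operator increase with $\nu$. In the perturbative theory such a property follows from the smallness of the $\nu$-derivative of the potential. Here this derivative can grow like a power of $l$, and we have to exhibit a cancellation.
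\item In Section \ref{exact} we show that this monotonicity suffices to correct the approximate solutions to exact ones. We use Bourgain's separation of singular sites \cite{Bo}, the variation of eigenvalues as in \cite{BB2}, and exponential weights as in \cite{CT}. The idea of playing approximate solutions of high order against polynomially small spectral gaps appears, for elliptic problems, in work of Malchiodi and Montenegro \cite{MM}.
\end{enumerate}
We give proofs of the versions of these tools that we need. Floer theory is not used.

\section{Properties of the fast oscillations}\label{fast}

Fix $R\geq2$ and write $I=[1/R,R]$ and $\DD=\DD_R$. Our parameter is $\nu=\omega^{-2}\in I$, and a dot denotes the derivative with respect to $\nu$. We write $z=(t,x)\in\T^D$ and $\del=(\del_t,\nabla)$, where $\nabla$ is the gradient in $x$. For vectors and vector fields $\xi=(\xi_0,\xi')$ we put
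$$B(\xi,\tilde\xi)=\xi_0\tilde\xi_0-\nu\,\xi'\cdot\tilde\xi',\qquad \Div\xi=\del_t\xi_0-\nu\,\nabla\cdot\xi',\qquad \Box=\Div\del=\del_t^2-\nu\Delta.$$
All tori carry the normalized measure, and $(\cdot,\cdot)$ and $\|\cdot\|$ denote the $L^2$ product and norm. The constants $c,C>0$ in this section do not depend on $l$ or $\nu$.

Let $l$ be a large integer and $\eps=l^{-1/r}$, so that $1/l=\eps^r\leq\eps$. The substitution
\begin{equation}\label{subst}
u(t,x)=(l\omega)^{1/r}\,W(\omega t,x)
\end{equation}
turns \eqref{nlw} into the equation $\Box W+l^2P(W)=0$ on $\T^D$, where
$$P(W)=W^p+\sum_{i<p}\eps^{p-i}b_iW^i,\qquad b_i=\nu^{(p-i)/2r}a_i.$$
In order to prove both theorems at once, we fix an integer $m>3r$ and study
\begin{equation}\label{scaled}
F(W):=\Box W+l^2P(W)+l^2\eps^m\beta\cos lt=0
\end{equation}
in two cases. In \emph{Case I}, condition (G1) holds and $\beta=0$. In \emph{Case II}, condition (G2) holds and $\beta=\nu^{p/2r}$, which amounts to replacing $a_0$ by $a_0+\eps^{m-p}\cos lt$.

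We begin with the linearization $\LL=\del_\theta^2+pU^{p-1}$ of the ordinary differential equation. A direct computation gives
\begin{equation}\label{LU}
\LL U'=0,\qquad \LL U=-2rU'',\qquad \LL(U+r\theta U')=0.
\end{equation}
Thus the bounded solutions of $\LL y=0$ on $\R$ are the multiples of $U'$. On $L^2(\T)$ we write $\LL^{-1}$ for the operator which vanishes on $U'$ and inverts $\LL$ on the orthogonal complement of $U'$. At frequency $l$ the corresponding operator on $L^2(\T)$ and its null vector are
$$\KK=\del_t^2+l^2pU^{p-1}(lt),\qquad Z_0(t)=U'(lt).$$
For $\chi\in H^1(\T)$ the expression $(|\KK|\chi,\chi)$ is understood as a quadratic form. The first lemma says that the only modes on which $\KK$ is small compared to $l^2$ are slow modulations of $Z_0$. For the relation between Floquet spectra and modulation theory see \cite{JMMP}.

\begin{lemma}\label{hill}
For each $l$ there is a linear map $\chi\mapsto\alpha$ from $L^2(\T,\R)$ to the real trigonometric polynomials of degree less than $l/2$ which sends $Z_0$ to $1$ and satisfies $\|\alpha\|\leq C\|\chi\|$. For $\chi\in H^1$ and $\psi=\chi-\alpha Z_0$ we have
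$$\|\alpha'\|^2+\|\psi'\|^2+l^2\|\psi\|^2\leq C\,(|\KK|\chi,\chi).$$
\end{lemma}

\begin{proof}
For $|\xi|\leq1/2$ consider $\LL_\xi=(\del_\theta+i\xi)^2+pU^{p-1}$ on $L^2(\T,\mathbb C)$. This is an analytic family of self-adjoint operators with compact resolvent, and
\begin{equation}\label{garding}
\|y\|_{H^1}^2\leq C\big((|\LL_\xi|y,y)+\|y\|^2\big).
\end{equation}
Let $aU'$ be the orthogonal projection of $y$ to $\mathbb CU'$. We claim that
\begin{equation}\label{bloch}
\xi^2|a|^2+\|y-aU'\|_{H^1}^2\leq C\,(|\LL_\xi|y,y).
\end{equation}
If $\LL_\xi y=0$, then $e^{i\xi\theta}y$ is a bounded solution of $\LL(\cdot)=0$, hence a multiple of the periodic function $U'$. So $\LL_\xi$ is invertible for $\xi\neq0$, and \eqref{bloch} follows from \eqref{garding} when $\xi$ stays away from $0$.

For small $\xi$ the simple eigenvalue $0$ of $\LL$ continues to an eigenvalue $\lambda(\xi)$ with eigenfunction $y_\xi=U'+O(\xi)$ in $H^2$, while the rest of the spectrum stays away from $0$; see \cite[Ch.~VII]{Ka}. By \eqref{LU},
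$$\LL_\xi(U'+i\xi U/r)=-(1+2/r)\,\xi^2U'+O(\xi^3).$$
Pairing with $y_\xi$ gives $\lambda(\xi)=-(1+2/r)\xi^2+O(\xi^3)$. Write $y=a'y_\xi+y^\perp$ with $y^\perp$ orthogonal to $y_\xi$. Then $(|\LL_\xi|y,y)\geq c(\xi^2|a'|^2+\|y^\perp\|_{H^1}^2)$ by \eqref{garding}. Since $|a|\leq C(|a'|+\|y^\perp\|)$ and $\|y-aU'\|_{H^1}\leq C(|\xi a'|+\|y^\perp\|_{H^1})$, the claim follows.

Sorting Fourier modes by their residue modulo $l$, we write
$$\chi(t)=\sum_{-l/2<j\leq l/2}e^{ijt}\chi_j(lt).$$
The summands are orthogonal, and $\KK$ acts on $\chi_j$ as $l^2\LL_{j/l}$. Let $\alpha_jU'$ be the orthogonal projection of $\chi_j$ to $\mathbb CU'$ and set $\alpha=\sum_{|j|<l/2}\alpha_je^{ijt}$. This function is real, because $\chi_{-j}=\overline{\chi_j}$ for $|j|<l/2$. Now multiply \eqref{bloch} by $l^2$ and sum over $j$, noting that for $\xi=1/2$ it controls the full norm $\|y\|_{H^1}$.
\end{proof}

Next we construct the approximate solutions. Let $I_l$ be the set of $\nu\in I$ at distance at most $R/l$ from $\DD$.

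\begin{lemma}\label{wkb}
For every integer $A\geq m$ there are polynomials in $\eps$,
$$Y=U(\theta)+\sum_{k\geq1}\eps^kY_k(\nu,z,\theta),\qquad \varphi=\sum_{k\geq1}\eps^k\varphi_k(\nu,z),$$
with coefficients that are smooth on $I\times\T^D\times\T$ and independent of $l$, such that the following holds. Put
$$S=t+\varphi,\qquad W_*=Y(\nu,z,lS),\qquad Z=Y_\theta(\nu,z,lS),\qquad H=\Box+l^2P'(W_*).$$
Then
$$F(W_*)=O(l^{-A}),\qquad HZ-l^2\eps^m\beta\sin lt=O(l^{-A})$$
on $I_l\times\T^D$, together with all derivatives in $(\nu,z)$ up to order $A$. In Case I the function $W_*$ is even and $S,Z$ are odd under $\iota$. In Case II we have $\varphi_1=\dots=\varphi_r=0$.
\end{lemma}

\begin{proof}
The chain rule gives
\begin{equation}\label{FE}
F(W_*)=l^2E(\nu,z,lS),\qquad HZ=l^2E_\theta(\nu,z,lS)+l^2\eps^m\beta\sin lt,
\end{equation}
where, with $\del$ and $\Box$ acting at fixed $\theta$,
\begin{align*}
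E={}&B(\del S,\del S)\,Y_{\theta\theta}+P(Y)+\eps^r\big(2B(\del S,\del Y_\theta)+Y_\theta\,\Box S\big)\\
&+\eps^{2r}\,\Box Y+\eps^m\beta\cos(\theta-\eps^{-r}\varphi).
\end{align*}
Let $\av{\cdot}$ denote the mean over $\theta$. The functions $Y_{\theta\theta}Y_\theta$, $P(Y)Y_\theta$ and $B(\del Y,\del Y_\theta)$ are $\theta$-derivatives. Therefore $\av{EY_\theta}=\eps^r\CC$, where
$$\CC=\Div\big(\av{Y_\theta^2}\,\del S+\eps^r\av{Y_\theta\,\del Y}\big)+\eps^{m-r}\beta\,\Gamma,\qquad \Gamma=\av{Y_\theta\cos(\theta-\eps^{-r}\varphi)}.$$
We first construct $Y$ and $\varphi$ as formal power series, and a subscript $k$ denotes the coefficient of $\eps^k$. In Case II the first $r$ steps are carried out without the terms containing $\beta$. They will give $\varphi_1=\dots=\varphi_r=0$, after which $\eps^{-r}\varphi$ is a power series without constant term and the terms containing $\beta$ are of order greater than $2r$.

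The construction requires an inverse of $\mathcal M=(1+2/r)\del_t^2-\nu\Delta$. Its eigenvalues $\lambda_n=r^{-1}(\nu r|n'|^2-(r+2)n_0^2)$ satisfy $|\lambda_n|\geq\gamma|n|^{-2R}$ for $\nu\in\DD$ and $n\neq0$, where $\gamma=R^{-1}r^{-R-1}$. Choose a smooth function $\vartheta$ which vanishes near $0$ and equals $1$ outside $[-1/2,1/2]$. Let $\mathcal R$ be the Fourier multiplier with symbol $\vartheta(|n|^{2R}\lambda_n/\gamma)/\lambda_n$ for $n\neq0$ and symbol $0$ for $n=0$. Every $\nu$-derivative of the symbol grows at most polynomially in $n$, so $\mathcal R$ preserves $C^\infty(I\times\T^D)$. Call a smooth function \emph{flat} if all its derivatives, including the function itself, vanish for $\nu\in\DD$. If $v$ has mean zero in $z$, then $\mathcal M\mathcal Rv-v$ is flat, since each of its Fourier coefficients vanishes in a neighbourhood of $\DD$.

We have $E_0=0$ and $\CC_0=0$. Moreover $\Gamma_0=\av{U'\cos\theta}=0$, since $U$ is even. Suppose that $Y_j,\varphi_j$ are known for $j<k$. Then
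$$E_k=\LL Y_k+2\,\del_t\varphi_k\,U''+E_k^0,$$
where $E^0_k$ is already determined. Whatever $\varphi_k$ will be, we set
$$Y_k=r^{-1}\del_t\varphi_k\,U-\LL^{-1}E^0_k.$$
By \eqref{LU}, $E_k$ is then the product of $U'$ with a function of $(\nu,z)$. Furthermore
$$\CC_k=\av{U'^2}\,\Box\varphi_k+2\,\del_t\av{U'\del_\theta Y_k}+\dots=\av{U'^2}\,\mathcal M\varphi_k+\CC^0_k,$$
where the dots and $\CC^0_k$ are already determined. Here we use that $\Gamma_{k+r-m}$ involves only $Y_j,\varphi_j$ with $j\leq k+2r-m<k$. The mean of $\CC^0_k$ in $z$ equals that of $\beta\,\Gamma_{k+r-m}$, and we will arrange that this is zero. Then
$$\varphi_k=-\av{U'^2}^{-1}\,\mathcal R\,\CC^0_k+\bar\varphi_k(\nu)$$
makes $\CC_k$ flat, for any choice of the smooth function $\bar\varphi_k$.

In Case I the condition on the mean is empty, and we take $\bar\varphi_k=0$. By induction, $E_k^0$ and $Y_k$ are even and $\CC_k^0$ and $\varphi_k$ are odd under $(z,\theta)\mapsto(\iota z,-\theta)$. This gives the stated symmetries.

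In Case II we take $\bar\varphi_k=0$ for $k\leq r$. We always have $E_1^0=b_{p-1}U^{p-1}$. Hence $\LL^{-1}E_1^0=b_{p-1}/p$ does not depend on $\theta$, so $\CC_1^0=0$ and $\varphi_1=0$. This is all we need if $p=3$. Otherwise (G2) shows by induction that, for $k\leq r$, the functions $E^0_k$ and $Y_k$ do not depend on $t$ and that $\CC^0_k=0$, $\varphi_k=0$. Indeed, the term $\eps^r\av{Y_\theta\del Y}$ starts at order $r+1$, so $\CC_k^0$ is the $t$-derivative of a function independent of $t$. For $k>r$ we have
$$\Gamma_{k-r}=\av{U'\sin\theta}\,\varphi_k+\text{terms that are already determined}.$$
Since $U'$ is odd and has no zero in $(0,\pi)$, the number $\av{U'\sin\theta}$ is not zero. We choose $\bar\varphi_k$ so that $\Gamma_{k-r}$ has mean zero in $z$. This is the condition needed at the later step $k+m-2r$.

In both cases we end up with $E=y\,U'$ for a formal series $y$ in $\eps$ whose coefficients depend on $(\nu,z)$ only. It satisfies $y\av{U'Y_\theta}=\eps^r\CC$, and the series $\av{U'Y_\theta}$ is invertible. So all $E_k$ are flat.

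Finally, truncate $Y$ and $\varphi$ at a large order $k_*$. Then $E$ is a smooth function of $(\eps,\nu,z,\theta)$ whose Taylor coefficients in $\eps$ up to order $k_*$ are flat. By Taylor's theorem in $\nu$, a flat function decays faster than any power of $1/l$ on $I_l$. Hence all derivatives of $E$ in $(\nu,z,\theta)$ are $O(\eps^{k_*})$ for $\nu\in I_l$. By \eqref{FE} it suffices to take $k_*\geq r(2A+2)$.
\end{proof}

Let $X$ denote the space of smooth real functions on $\T^D$ in Case II, and the subspace of $\iota$-invariant functions in Case I. We come to the central estimate. Note that the potential in $\dot H=-\Delta+l^2\del_\nu\big(P'(W_*)\big)$ has no sign, and that the bound we have for it is $O(l^3\eps)$.

\begin{proposition}\label{monotone}
There is $c>0$ such that for all large $l$, all $\nu\in I_l$ and all $v\in X$,
$$\|v\|=1,\quad \|Hv\|\leq l^{-m}\qquad\Longrightarrow\qquad (\dot Hv,v)\geq c.$$
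\end{proposition}

\begin{proof}
\emph{Step 1: straightening the phase.} The map $\Psi(t,x)=(S(t,x),x)$ is a diffeomorphism of $\T^D$ which is $O(\eps)$-close to the identity, with all derivatives in $(\nu,z)$. Changing variables, we find
$$Q(w,w'):=\big(H(w\circ\Psi),w'\circ\Psi\big)=\int_{\T^D}\Big(-G(\del w,\del w')+l^2\,\mathcal V(\nu,z,lt)\,ww'\Big).$$
Here $G=B+O(\eps)$ is a symmetric bilinear form depending on $(\nu,z)$, and $\mathcal V(\nu,z,\theta)=pU^{p-1}(\theta)+O(\eps)$. Likewise $\tilde Z=Z\circ\Psi^{-1}$ equals $\mathcal Z(\nu,z,lt)$ with $\mathcal Z=U'(\theta)+O(\eps)$. These three estimates hold with all derivatives in $(\nu,z,\theta)$. In particular $\tilde Z-Z_0$ and $l^{-1}\del(\tilde Z-Z_0)$ are $O(\eps)$, and so are their $\nu$-derivatives. Since $m>3r$, Lemma \ref{wkb} shows that $HZ$ and its first derivatives are $O(\eps)$ for $\nu\in I_l$. Hence
$$Q(\tilde Z,w)=\int\zeta w,\qquad \zeta=(HZ/\del_tS)\circ\Psi^{-1},\qquad |\zeta|+|\dot\zeta|\leq C\eps.$$

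\emph{Step 2: the cancellation.} Write $Q(w)=Q(w,w)$. The product rule gives
$$Q(\alpha\tilde Z,\psi)=Q(\tilde Z,\alpha\psi)-\int G(\del\alpha,\tilde Z\del\psi-\psi\del\tilde Z)$$
for smooth $\alpha,\psi$. Using this also with $\alpha\tilde Z$ in place of $\psi$, we obtain
\begin{equation}\label{ground}
\begin{split}
Q(\alpha\tilde Z+\psi)={}&Q(\psi)-2\int G(\del\alpha,\tilde Z\del\psi-\psi\del\tilde Z)\\
&-\int\tilde Z^2G(\del\alpha,\del\alpha)+\int\zeta\,(\alpha^2\tilde Z+2\alpha\psi).
\end{split}
\end{equation}
By density this holds for $\alpha,\psi\in H^1$. The point is that no term of size $l^2\alpha^2$ occurs. The same identity, with $B,Z_0,0$ in place of $G,\tilde Z,\zeta$, holds for the model form
$$Q_0(\chi)=(\KK\chi,\chi)+\nu\|\nabla\chi\|^2.$$

Given $\chi\in H^1(\T^D)$, apply Lemma \ref{hill} for each $x$ to write $\chi=\alpha Z_0+\psi$. This decomposition does not depend on $\nu$ and commutes with $\nabla$. With the notation
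$$[\chi]^2=(|\KK|\chi,\chi)+\|\nabla\chi\|^2$$
we therefore have
\begin{equation}\label{decomp}
\|\del\alpha\|^2+\|\del\psi\|^2+l^2\|\psi\|^2\leq C[\chi]^2,\qquad \|\alpha\|\leq C\|\chi\|.
\end{equation}
Define a quadratic form $Q_1$ by $Q(\alpha\tilde Z+\psi)=Q_0(\chi)+Q_1(\chi)$. We subtract the two versions of \eqref{ground} and use Step 1 and \eqref{decomp}. This gives
\begin{equation}\label{Q1}
\begin{split}
|Q_1(\chi)|+|\dot Q_1(\chi)|&\leq C\eps\big(\|\alpha\|^2+\|\del\alpha\|^2+\|\del\psi\|^2+l^2\|\psi\|^2\big)\\
&\leq C\eps\big([\chi]^2+\|\chi\|^2\big).
\end{split}
\end{equation}

Set $\TT\chi=(\alpha\tilde Z+\psi)\circ\Psi=(\chi+\alpha(\tilde Z-Z_0))\circ\Psi$. The time frequencies of $\alpha$ are less than $l/2$. Hence $\chi\mapsto\alpha(\tilde Z-Z_0)$ has operator norm $O(\eps)$ on $L^2$, and also on $H^2$ with the norm $\sum_{j\leq2}l^{-j}\|\del^j\chi\|$. So $\TT$ is invertible on $H^2$, and $\TT^{\pm1}$ are bounded on $L^2$ uniformly in $l$. For fixed $\chi\in H^2$ the map $\nu\mapsto\TT\chi$ is differentiable with values in $H^1$, and $\|\dot\TT\chi\|\leq Cl([\chi]+\|\chi\|)$ by \eqref{decomp}.

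\emph{Step 3: approximate null vectors.} Let $v$ be as in the statement and put $\chi=\TT^{-1}v$, so that $\|\chi\|\leq C$. We differentiate the identity $(H\TT\chi,\TT\chi)=Q_0(\chi)+Q_1(\chi)$ with respect to $\nu$, keeping $\chi$ fixed:
$$(\dot Hv,v)+2(Hv,\dot\TT\chi)=\|\nabla\chi\|^2+\dot Q_1(\chi).$$
Since $l\|Hv\|\leq\eps$, we get from \eqref{Q1} that
\begin{equation}\label{lower}
(\dot Hv,v)\geq\|\nabla\chi\|^2-C\eps([\chi]^2+1).
\end{equation}
Next we test the equation with $\chi^\sharp=\operatorname{sgn}(\KK)\chi$. The operator $\operatorname{sgn}(\KK)$ does not increase any of $\|\chi\|$, $\|\nabla\chi\|$ and $[\chi]$. By the polarized form of \eqref{Q1},
$$(|\KK|\chi,\chi)-\nu\|\nabla\chi\|^2\leq Q_0(\chi,\chi^\sharp)=(Hv,\TT\chi^\sharp)-Q_1(\chi,\chi^\sharp)\leq C\eps([\chi]^2+1).$$
For large $l$ this yields $\|\nabla\chi\|^2\geq c[\chi]^2-C\eps$, and \eqref{lower} becomes $(\dot Hv,v)\geq c[\chi]^2-C\eps$. Let $\bar\alpha$ be the mean of $\alpha$ over $\T^D$. Poincar\'e's inequality and \eqref{decomp} give $\|\chi-\bar\alpha Z_0\|\leq C[\chi]$. As $\TT Z_0=Z$, we conclude that
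$$(\dot Hv,v)\geq c\,\dist_{L^2}(v,\R Z)^2-C\eps.$$

It remains to bound this distance from below. In Case I it equals $1$, because $v$ is even and $Z$ is odd. In Case II we have $(v,HZ)=(Hv,Z)=O(l^{-m})$. Since $\eps^m\geq l^{-m}$ and $A\geq m$, Lemma \ref{wkb} gives $(v,\sin lt)=O(l^{-2})$. On the other hand $l\varphi=O(\eps)$ in this case, so $Z=Z_0+O(\eps)$ and $|(Z,\sin lt)|\geq c$. If $\|v-aZ\|=\delta$, it follows that $|a|\leq C(\delta+l^{-2})$. Together with $1\leq\delta+C|a|$ this forces $\delta\geq c$.
\end{proof}

\section{From approximate to exact solutions}\label{exact}

We keep $R$, $I$, $\DD$ and $X$ as before. Let $\Pi_N$ be the projection to the Fourier modes with $|n|\leq N$. For $\sigma\geq0$, and for a family of functions $f(\nu)$ on $\T^D$ parametrized by a set $\GG\subset I$, we use the norms
$$|f|_\sigma=\sum_{n\in\Z^D}|\hat f(n)|\,e^{\sigma|n|},\qquad |f|_{\sigma,\GG}=\sup_{\nu\in\GG}|f(\nu)|_\sigma+\sup_{\nu\neq\nu'\in\GG}\frac{|f(\nu)-f(\nu')|_\sigma}{|\nu-\nu'|}.$$
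Both are Banach algebra norms. The theorems of Section \ref{results} will follow from the next statement, in which the potential need not be small.

\begin{theorem}\label{correction}
There are integers $M$ and $K_*$, depending only on $d,p,R$, with the following property. Let $K\geq K_*$ be an integer and $J\subset I$ a compact interval of positive length. Let $c_0,\dots,c_p,W_*\in C^\infty(J\times\T^D)$ belong to $X$ for each $\nu$, and put
$$F(W)=\Box W+\sum_{i=0}^pc_iW^i,\qquad V=\sum_{i=1}^p i\,c_iW_*^{i-1},\qquad H=\Box+V.$$
Assume that
\begin{itemize}
\item[(A1)] $|f|_{0,J}<K$ and $|(\del_t^2+\Delta)^Mf|_{0,J}<K^M$ for $f\in\{c_0,\dots,c_p,W_*\}$,
\item[(A2)] $|F(W_*)|_{0,J}<K^{-M}$,
\item[(A3)] $(\dot Hv,v)\geq1/K$ whenever $\nu\in J$, $v\in X$, $\|v\|=1$ and $\|Hv\|\leq1/K$.
\end{itemize}
Then there is a set $\Sigma$ with $\hc_{1/R}(\Sigma)\leq1/K$ such that for every $\nu\in(J\cap\DD)\setminus\Sigma$ the equation $F(W)=0$ has a smooth solution $W\in X$ with $\|W-W_*\|_{C^1}\leq1/K$.
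\end{theorem}

Until the end of its proof, constants $C$ depend only on $d,p,R$, and inequalities are asserted for $K\geq K_*$ with $K_*$ large enough. We start with Bourgain's observation that long chains of lattice points cannot stay close to the light cone; compare \cite{Bo,BB2}.

\begin{lemma}\label{chain}
There is an integer $C_1=C_1(d,R)\geq1$ such that the following holds for $\nu\in\DD$ and $\Lambda\geq2$. If $n^1,\dots,n^k\in\Z^D$ are distinct points with $|B(n^i,n^i)|\leq\Lambda$ and $|n^{i+1}-n^i|\leq\Lambda$, then $k\leq\Lambda^{C_1}$.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_e\in\Z^D$ be linearly independent and of length at most $\Lambda'$, where $\Lambda'\geq2$. Let $\xi\in\Z^e$ be the vector of their time components and $G$ the Euclidean Gram matrix of their space components. Then
$$\det\big(B(f_a,f_b)\big)=\det(\xi\xi^{\top}-\nu G)=(-\nu)^{e-1}(k_1-\nu k_2),$$
with the integers $k_1=\xi^\top\operatorname{adj}(G)\,\xi$ and $k_2=\det G\in[0,\Lambda'^{2D}]$. They are not both zero, because for $\nu=-1$ the left side is a positive Gram determinant. For $\nu\in\DD$ the determinant therefore has modulus at least $\Lambda'^{-C}$. So $B$ is nondegenerate on the span of the $f_a$. By Cramer's rule, the $B$-orthogonal projection $\operatorname{pr}$ to this span satisfies
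\begin{equation}\label{proj}
|\operatorname{pr}n|\leq\Lambda'^{C}\max_a|B(n,f_a)|.
\end{equation}

We argue by induction on the rank of the chain, by which we mean the dimension of the span of the differences $n^i-n^{j}$. A chain of rank $0$ has one element. Suppose that chains of rank less than $e$ have at most $k'$ elements, with $k'\leq\Lambda^C$, and consider a chain of rank $e$ with more than $k'$ elements. Each $n^i$ lies in a block of $k'+1$ consecutive elements, and this block has rank $e$. Hence the span of all differences has a basis of vectors $f_a=n^{j_a}-n^i$ of length at most $\Lambda'=k'\Lambda$. We have
$$|2B(n^i,f_a)|=|B(n^{j_a},n^{j_a})-B(n^i,n^i)-B(f_a,f_a)|\leq\Lambda'^{C}.$$
By \eqref{proj}, $|\operatorname{pr}n^i|\leq\Lambda'^C$ for every $i$, and the projection does not depend on $i$. Since $n^i-n^1=\operatorname{pr}n^i-\operatorname{pr}n^1$, the chain lies in a ball of radius $2\Lambda'^C$. So it has at most $\Lambda^C$ elements, with a new constant $C$.
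\end{proof}

We now approximate the problem by finite-dimensional ones. Fix the exponents
\begin{gather*}
\kappa=(p+2)(C_1+1)+3,\qquad \tau=R(D+2)+1,\qquad \mu=2\tau+2D+3,\\
M_0=4\kappa\mu,\qquad M=\kappa M_0+p+2,
\end{gather*}
and note that $\kappa\geq2p+7$. The functions $f$ in (A1) satisfy
\begin{equation}\label{tails}
|(1-\Pi_L)f|_{0,J}\leq L^{-M}\quad\text{for }L\geq K,\qquad\qquad \|f\|_{C^1(\T^D)}\leq CK^2.
\end{equation}
In particular $|V|_{0,J}\leq K^{p+1}$ and $\|V\|_{C^1(\T^D)}\leq CK^{p+1}$. The next lemma bounds the set of resonant parameters at one scale.

\begin{lemma}\label{wegner}
Let $N\geq K^\kappa$, and let $V_1:J\to X$ satisfy $|V_1|_{0,J}\leq K^{-2}$. Let $\Sigma_N$ be the set of $\nu\in J$ for which the operator $H_N=\Pi_N(H+V_1)$ on $\Pi_NX$ has an eigenvalue in $(-N^{-\tau},N^{-\tau})$. Then $\hc_{1/R}(\Sigma_N)\leq1/N$.
\end{lemma}

\begin{proof}
Order the eigenvalues of the symmetric operator $H_N$ by size and let $\lambda(\nu)$ be one of them. Both $H_N$ and $\lambda$ are Lipschitz in $\nu$. At a point $\nu$ where both are differentiable, there is a unit eigenvector $v$ for $\lambda(\nu)$ with $\dot\lambda=(\dot H_Nv,v)$. Indeed, let $v$ be a limit of unit eigenvectors $v_i$ for $\lambda(\nu_i)$, where $\nu_i\to\nu$, and divide the identity $(\lambda(\nu_i)-\lambda(\nu))(v_i,v)=((H_N(\nu_i)-H_N(\nu))v_i,v)$ by $\nu_i-\nu$. Thus $\dot\lambda\geq(\dot Hv,v)-K^{-2}$.

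Suppose that $|\lambda(\nu)|<N^{-\tau}$. We claim that $(\dot Hv,v)\geq1/K$. If $\|\nabla v\|^2\geq2K^{p+1}$, this is clear from $\dot H=-\Delta+\dot V$. Otherwise the identity
$$\lambda=-\|\del_tv\|^2+\nu\|\nabla v\|^2+((V+V_1)v,v)$$
gives $\|\del v\|^2\leq CK^{p+1}$, and hence $\|\del(Vv)\|\leq K^{2p+3}$. Since $Hv=\lambda v-\Pi_N(V_1v)+(1-\Pi_N)(Vv)$, we get
$$\|Hv\|\leq N^{-\tau}+K^{-2}+K^{2p+3}/N\leq1/K,$$
and the claim follows from (A3).

So $\dot\lambda\geq1/(2K)$ almost everywhere on $\{|\lambda|<N^{-\tau}\}$. The Lipschitz function obtained by truncating $\lambda$ at $\pm N^{-\tau}$ is therefore nondecreasing, and $\{|\lambda|<N^{-\tau}\}$ is an interval of length at most $4KN^{-\tau}\leq N^{1-\tau}$. There are at most $(3N)^D$ eigenvalues, and $(3N)^DN^{(1-\tau)/R}\leq1/N$.
\end{proof}

For nonresonant parameters, Lemma \ref{chain} turns the $L^2$ bound for the inverse into a bound with exponential weights.

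\begin{lemma}\label{weights}
Let $\nu\in\DD$, let $L\geq K$ be an integer, $N=L^\kappa$ and $\sigma=L/N$. Let $\tilde V\in\Pi_{pL}X$ with $|\tilde V|_0\leq L^{p+1}$. Suppose that $H_N=\Pi_N(\Box+\tilde V)$ on $\Pi_NX$ has no eigenvalue in $(-N^{-\tau},N^{-\tau})$. Then
$$|H_N^{-1}f|_\sigma\leq N^{\tau+D}|f|_\sigma\qquad\text{for all }f\in\Pi_NX.$$
\end{lemma}

\begin{proof}
The symbol of $\Box$ is $-B(n,n)$. Let $\mathcal S=\{n\in\Z^D:|B(n,n)|\leq2L^{p+1}\}$ be the set of singular sites, and put $\ell=pL^2$.

We first show that $H_N^{-1}$ is small away from $\mathcal S$. Let $f\in\Pi_NX$ have Fourier support at distance more than $\ell$ from $\mathcal S$. Define $f_0=f$, $w_i=\Box^{-1}f_i$ and $f_{i+1}=-\Pi_N(\tilde Vw_i)$ for $0\leq i<L$. The support moves by at most $pL$ in each step, so it never meets $\mathcal S$. Hence $\|w_i\|\leq\|f_i\|/(2L^{p+1})$ and $\|f_{i+1}\|\leq\|f_i\|/2$. Since $H_N\sum_iw_i=f-f_L$, we find
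\begin{equation}\label{regular}
\|H_N^{-1}f\|\leq(L^{-p-1}+N^\tau2^{-L})\|f\|\leq2L^{-p-1}\|f\|.
\end{equation}

Let $\mathcal N$ be the set of lattice points at distance at most $2\ell$ from $\mathcal S$. Divide it into clusters, two points being in the same cluster if they can be joined within $\mathcal N$ by steps of length at most $pL$. Replace each point of such a path by a singular site within distance $2\ell$ and erase loops. The result is a chain as in Lemma \ref{chain} with $\Lambda=L^{p+2}$. So each cluster has diameter at most $4\ell+\Lambda^{C_1+1}\leq L^{\kappa-2}$.

For $n\in\mathcal N$ let $h(n)$ be the maximum of $\sigma|\cdot|$ over the cluster of $n$, and for $n\notin\mathcal N$ let $h(n)=\sigma|n|$. Then
$$0\leq h(n)-\sigma|n|\leq1/L,\qquad\qquad |h(n)-h(\tilde n)|\leq2/L\quad\text{if }|n-\tilde n|\leq pL.$$
The function $h$ is invariant under $n\mapsto-n$ and under $\iota$, so the Fourier multipliers $e^{\pm h}$ act on $\Pi_NX$. We have $e^hH_Ne^{-h}=H_N+\mathcal E$, where $\mathcal E$ has the matrix entries
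$$\widehat{\tilde V}(n-\tilde n)\,\big(e^{h(n)-h(\tilde n)}-1\big),\qquad |n|,|\tilde n|\leq N.$$
By Young's inequality $\|\mathcal E\|\leq4L^p$. If $\dist(n,\mathcal S)\leq\ell$ and $|n-\tilde n|\leq pL$, then $n$ and $\tilde n$ lie in the same cluster and the entry vanishes. Hence \eqref{regular} applies to the range of $\mathcal E$, and $\|H_N^{-1}\mathcal E\|\leq8/L\leq1/2$. It follows that $\|e^hH_N^{-1}e^{-h}\|\leq2N^\tau$. By the Cauchy--Schwarz inequality,
$$|H_N^{-1}f|_\sigma\leq(3N)^{D/2}\|e^hH_N^{-1}f\|\leq2(3N)^{D/2}N^\tau\|e^hf\|\leq N^{\tau+D}|f|_\sigma.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{correction}]
Put $K_j=K^{\kappa^j}$. We construct compact sets $J\cap\DD=\GG_0\supset\GG_1\supset\dots$ and maps $W_j:\GG_j\to\Pi_{K_j}X$ with
\begin{equation}\label{induction}
|F(W_j)|_{0,\GG_j}\leq K_j^{-M_0},\qquad |W_j-W_*|_{0,\GG_j}\leq K^{-M}+\sum_{i<j}K_i^{-M_0/2}.
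\end{equation}
If some $\GG_j$ is empty we stop. We take $W_0=\Pi_KW_*$. By (A1) and \eqref{tails} we have $|F(W_0)-F(W_*)|_{0,J}\leq CK^{p-M}$, so \eqref{induction} holds for $j=0$ by (A2).

Assume \eqref{induction} for some $j$, and write $L=K_j$, $N=K_{j+1}=L^\kappa$ and $\sigma=L/N$. Let $F_L$ be obtained from $F$ by replacing each $c_i$ with $\Pi_Lc_i$. The linearization of $F_L$ at $W_j$ is $\Box+\tilde V$, where $\tilde V=\sum_ii(\Pi_Lc_i)W_j^{i-1}$ has degree at most $pL$. From \eqref{tails} and \eqref{induction} we get
$$|\tilde V|_{0,\GG_j}\leq L^{p+1},\qquad |\tilde V-V|_{0,\GG_j}\leq K^{-2},$$
as well as
\begin{equation}\label{eta}
\eta_j:=|F_L(W_j)|_{0,\GG_j}\leq|F(W_j)|_{0,\GG_j}+CK^p\max_i|(1-\Pi_L)c_i|_{0,J}\leq2N^{-4\mu}.
\end{equation}
Extend $\tilde V-V$ to a map $V_1$ on $J$, affinely on the gaps of $\GG_j$ and by constants at the two ends. This does not increase the norm. With $\Sigma_N$ as in Lemma \ref{wegner}, which is open in $J$, we set $\GG_{j+1}=\GG_j\setminus\Sigma_N$.

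For $\nu\in\GG_{j+1}$, Lemma \ref{weights} applies to $H_N=\Pi_N(\Box+\tilde V)$. On trigonometric polynomials of degree at most $(p+1)L$ we have $|\cdot|_\sigma\leq2|\cdot|_0$. In particular $H_N(\nu)-H_N(\nu')$ has norm at most $(N^2+2L^{p+1})|\nu-\nu'|$ with respect to $|\cdot|_\sigma$. The resolvent identity then gives
$$|H_N^{-1}f|_{\sigma,\GG_{j+1}}\leq N^\mu|f|_{\sigma,\GG_{j+1}}.$$
For $w:\GG_{j+1}\to\Pi_NX$, the equation $\Pi_NF_L(W_j+w)=0$ is equivalent to
$$w=-H_N^{-1}\Pi_N\Big(F_L(W_j)+\sum_{i=2}^p\gamma_iw^i\Big),$$
where the coefficients $\gamma_i$ are polynomials in $W_j$ and the $\Pi_Lc_k$ and satisfy $|\gamma_i|_{\sigma,\GG_{j+1}}\leq CK^p\leq N$. Consider the right side on the ball
\begin{equation}\label{ball}
|w|_{\sigma,\GG_{j+1}}\leq4N^\mu\eta_j,\qquad\text{where}\quad 4N^\mu\eta_j\leq N^{-2\mu}=L^{-M_0/2}.
\end{equation}
Its Lipschitz constant there is at most $p^2N^{1-\mu}\leq1/2$, and its value at $0$ has norm at most $2N^\mu\eta_j$. So there is a fixed point $w_j$ in this ball. We set $W_{j+1}=W_j+w_j$, which satisfies the second inequality in \eqref{induction}. The new error is
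$$F(W_{j+1})=(1-\Pi_N)\sum_i(\Pi_Lc_i)W_{j+1}^i+\sum_i\big((1-\Pi_L)c_i\big)W_{j+1}^i.$$
Since $|W_{j+1}|_{\sigma,\GG_{j+1}}\leq CK$ and $\sigma N=L$, we obtain
\begin{equation}\label{newerror}
|F(W_{j+1})|_{0,\GG_{j+1}}\leq CK^{p+1}e^{-L}+CK^p\max_i|(1-\Pi_L)c_i|_{0,J}.
\end{equation}
By \eqref{tails} and the choice of $M$ this is at most $L^{-\kappa M_0}=N^{-M_0}$, which completes the induction.

The set $\Sigma=\bigcup_{j\geq1}\Sigma_{K_j}$ satisfies $\hc_{1/R}(\Sigma)\leq\sum_{j\geq1}1/K_j\leq1/K$. Let $\nu\in(J\cap\DD)\setminus\Sigma$. As the $c_i$ are smooth, \eqref{newerror} and \eqref{eta} show that $\eta_j$ decays faster than any power of $1/K_{j-1}$, and hence faster than any power of $1/K_{j+1}$. By \eqref{ball} the same is true of $|w_j|_0$. Since $w_j$ has degree at most $K_{j+1}$, the sequence $W_j$ converges in $C^\infty$ to a solution $W\in X$ of $F(W)=0$. Finally,
$$\|W-W_*\|_{C^1}\leq CK^{1-M}+C\sum_{j\geq1}K_j^{1-2\mu}\leq1/K.\qedhere$$
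\end{proof}

We can now combine this with the results of Section \ref{fast}.

\begin{proposition}\label{combine}
Consider \eqref{scaled} in Case I or Case II, with $R$ and $m$ fixed. For every large $l$ there is a set $\Sigma^l$ with $\hc_{1/R}(\Sigma^l)\leq l^{-2}$ such that for $\nu\in\DD_R\setminus\Sigma^l$ the equation has a smooth solution with
\begin{equation}\label{shape}
W=U(lS)+O(\eps),\qquad l^{-1}\del_tW=U'(lS)+O(\eps).
\end{equation}
In Case II the same holds, with a possibly different set $\Sigma^l$, if we add to $a_0$ any function from a sufficiently small neighbourhood of $0$ in $C^\infty(\T^D)$, which depends on $l$.
\end{proposition}

\begin{proof}
Take $M$ from Theorem \ref{correction}, put $K=l^{m+D+4}$, and apply Lemma \ref{wkb} with $A=(m+D+4)M+1$. Cut $I$ into $l$ closed intervals of equal length, and let $J$ be one which meets $\DD_R$. Then $J\subset I_l$.

We have $|f|_{0,J}\leq C\|f\|_{C^{D+1}(J\times\T^D)}$. The derivatives of order $k$ of $W_*$ and of the coefficients $c_i$ of \eqref{scaled} are $O(l^{k+2})$. So the two norms in (A1) are $O(l^{D+3})$ and $O(l^{2M+D+3})$, and (A1) holds for large $l$. Condition (A2) follows from Lemma \ref{wkb}, and (A3) from Proposition \ref{monotone}. Let $\Sigma^l$ be the union over $J$ of the sets given by Theorem \ref{correction}. Its content is at most $l/K\leq l^{-2}$. The estimates \eqref{shape} hold for $W_*$, and therefore for $W$.

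For the last statement we keep $l$ and $W_*$. A change of $a_0$ affects only $c_0$, which does not occur in (A3). The strict inequalities (A1) and (A2) persist under small changes, for each of the finitely many $J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reversible}]
Fix $R$, and apply Proposition \ref{combine} in Case I with $m=3r+1$, once for each of the two choices of $U$. Since $\sum l^{-2}<\infty$, the set of $\nu$ which lie in infinitely many of the exceptional sets has $\hc_{1/R}=0$. For every other $\nu\in\DD_R$ we obtain two solutions for all large $l$.

For each $x$, the map $t\mapsto lS(t,x)$ is a covering of $\T$ of degree $l$, and $U$ has exactly two zeros on $\T$, both simple. By \eqref{shape}, $W(\cdot,x)$ has exactly $2l$ zeros on $\T$, all simple. Moreover $S(0,0)=0$ because $S$ is odd, so $W(0,0)$ has the sign of $U(0)$. The functions $u$ defined by \eqref{subst} thus have all the stated properties.

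Let $\mathcal X$ be the set of $\nu$ for which the conclusion of the theorem fails. We have shown that $\hc_{1/R}(\mathcal X\cap\DD_R)=0$ for every $R$. As the sets $\DD_R$ increase, each $\mathcal X\cap\DD_R$ has Hausdorff dimension zero. The same is true of the complement of $\bigcup_R\DD_R$, hence of $\mathcal X$, and hence of the corresponding set of periods $T=2\pi\sqrt\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $\mathcal X_R(a_0)$ be the set of $\nu\in\DD_R$ for which \eqref{nlw} has no smooth solution with $\max|u|\geq R$. Let $\mathcal O_R$ be the interior of
$$\{a_0\in C^\infty(\T^D,\R):\ \hc_{1/R}(\mathcal X_R(a_0))<1/R\}.$$
We claim that $\mathcal O_R$ is dense. Given $a_0$ and $k$, choose $m>\max(3r,p+kr)$. Then $a_0+\eps^{m-p}\cos lt$ tends to $a_0$ in $C^k$ as $l\to\infty$. By Proposition \ref{combine} in Case II and by \eqref{subst}, this function lies in $\mathcal O_R$ for large $l$.

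So $\bigcap_R\mathcal O_R$ is residual. Let $a_0$ belong to this set, and fix $R_0$ and $s>0$. For all $R\geq\max(R_0,1/s)$ we have $\mathcal X_{R_0}(a_0)\subset\mathcal X_R(a_0)$, and the latter set is covered by intervals $J_i$ with $\sum|J_i|^s\leq\sum|J_i|^{1/R}<1/R$. Hence $\mathcal X_{R_0}(a_0)$ has Hausdorff dimension zero. For every Diophantine $\nu$ outside $\bigcup_{R_0}\mathcal X_{R_0}(a_0)$, problem \eqref{nlw} has smooth solutions of arbitrarily large amplitude.
\end{proof}

\end{document}
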